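# STABLE ERGODICITY OF LINEAR AUTOMORPHISMS OF THE TORUS WITHOUT KAM THEORY

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We give a short proof of the theorem of Rodriguez Hertz that pseudo-Anosov linear automorphisms of $\mathbb T^N$ with two dimensional center are stably ergodic. The proof needs neither KAM theory nor a description of the accessibility classes. It works in the $\mathcal C^1$ topology and without the pseudo-Anosov hypothesis. In an appendix we also remove the restriction on the dimension of the center.

## 1. Introduction

A matrix $A\in SL(N,\mathbb Z)$ acts on $\mathbb T^N=\mathbb R^N/\mathbb Z^N$ as a volume preserving automorphism. Let $E^s$, $E^c$, $E^u$ be the sums of its generalized eigenspaces for the eigenvalues of modulus less than, equal to and greater than one. We call $A$ *stably ergodic in the $\mathcal C^r$ topology* if every volume preserving diffeomorphism of class $\mathcal C^{\max(r,2)}$ that is $\mathcal C^r$ close enough to $A$ is ergodic.

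By Halmos [Ha], $A$ is ergodic exactly when none of its eigenvalues is a root of unity. By Anosov [A], it is stably ergodic in the $\mathcal C^1$ topology when $E^c=0$. Hirsch, Pugh and Shub [HPS] asked about the remaining case.

**Question 1.** *Must an ergodic linear automorphism of the torus be stably ergodic?*

An ergodic $A$ is *pseudo-Anosov* if its characteristic polynomial is irreducible and is not a polynomial in $t^n$ for any $n\ge2$. Rodriguez Hertz [RH] gave a positive answer for pseudo-Anosov automorphisms with $\dim E^c=2$, in the $\mathcal C^5$ topology for $N\geq 6$ and the $\mathcal C^{22}$ topology for $N=4$. Argentieri and Ulliana [AU] recently removed the pseudo-Anosov hypothesis, in the $\mathcal C^{22}$ topology. We give a simpler proof of a statement that contains both results.

**Theorem 1.1.** *Every ergodic linear automorphism of $\mathbb T^N$ with $\dim E^c=2$ is stably ergodic in the $\mathcal C^1$ topology.*

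For an ergodic $A$ the dimension of $E^c$ is even, since $\pm1$ are not eigenvalues. By Kronecker's theorem some eigenvalue lies off the unit circle, so $E^s$ and $E^u$ are both nontrivial. Thus $\dim E^c$ is $0$ or $2$ when $N\le5$, and we recover the main results of [RH].

**Corollary 1.2.** *All pseudo-Anosov automorphisms with $\dim E^c=2$, and all ergodic automorphisms with $N\le5$, are stably ergodic in the $\mathcal C^r$ topology for every $r\geq1$.*

The dimension of the center enters at one point only, where two paths in a plane are forced to cross. Appendix A, which is not needed for Theorem 1.1, replaces that step by a homological one and answers Question 1.

**Theorem 1.3.** *Every ergodic linear automorphism of $\mathbb T^N$ is stably ergodic in the $\mathcal C^1$ topology.*

A set is *$su$-saturated* if it is a union of stable leaves and also a union of unstable leaves. A partially hyperbolic diffeomorphism is *essentially accessible* if every measurable $su$-saturated set has zero or full volume. Like [RH] and [AU], we start from the criterion of Pugh and Shub [PS2], which we quote in the form of Burns and Wilkinson [BW, Theorem 0.1].

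**Theorem A.** *A volume preserving, partially hyperbolic, center bunched $\mathcal C^2$ diffeomorphism is ergodic if it is essentially accessible.*

The problem is therefore to show that each $f$ near $A$ is essentially accessible. The proofs in [RH] and [AU] establish a minimality theorem by algebraic topology and then classify the accessibility classes. They conclude that either $f$ is accessible or its stable and unstable foliations are jointly integrable. The second case is settled by two KAM theorems together with Diophantine estimates, and this is the source of the high regularity.

Our proof has no cases. A saturated set leaves a trace $Y$ on a center leaf, and $Y$ is invariant under holonomies. In Section 4 we show that a holonomy can bring any point within $\delta$ of any other, with distortion only a tiny power of $1/\delta$. This takes the pigeonhole principle and Brouwer's fixed point theorem. In Section 5 we show that this property alone forces $Y$ to have zero or full measure. This takes the pigeonhole principle again, now applied to derivatives, and Lebesgue's density theorem.

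Several ideas come from [RH]: the projection to a center leaf, the small power bounds for long holonomies, and the periodic repetition of an approximate return [RH, Sections 2 and 3, Proposition 4.6]. We prove what we need of them. The approximation of holonomies in Section 3 is standard, see [Br]. Group elements close to translations are a familiar tool for analytic actions on the circle, see [DKN, Section 2.2]. The subdivision in Lemma 5.2 is the usual way to find approximate grids in large sets, see [Du] and [FY]. To our knowledge the crossing argument, Theorem 5.1 and the result of Appendix A are new.

## 2. Preliminaries

Let $A$ be ergodic with $d=\dim E^c>0$. Put $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$, and write $x=x^s+x^c+x^u$. Fix $\lambda<1$ and Euclidean norms on $E^s$ and $E^u$ for which $\|A|_{E^s}\|<\lambda$ and $\|A^{-1}|_{E^u}\|<\lambda$.

Apart from Theorem A, we use only the following classical facts about partial hyperbolicity. See [BP], [HPS, Section 7], [PS1] and the book [Pe].

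**Theorem 2.1.** *There are $\alpha\in(0,\frac12]$ and a $\mathcal C^1$ neighborhood of $A$ in which every $\mathcal C^2$ diffeomorphism $f$ has the following properties.*

1. *There are invariant bundles $E^\sigma_f$, $\sigma=s,c,u,cs,cu$, which tend uniformly to $E^\sigma$ as $f\to A$ in the $\mathcal C^1$ topology. The bundle $E_f^c$ is $2\alpha$-Hölder.*
2. *Each $E_f^\sigma$ is tangent to an invariant continuous foliation $W^\sigma$ with $\mathcal C^1$ leaves. The foliations $W^c$ and $W^s$ subfoliate $W^{cs}$, and $W^c$ and $W^u$ subfoliate $W^{cu}$.*
3. *$W^u$ is absolutely continuous: a Borel subset of a $\mathcal C^1$ transversal is null in that transversal if and only if the union of the unstable leaves through it has zero volume.*

The constants are chosen in the following order. First comes $\varepsilon>0$, subject to finitely many smallness conditions that depend only on $A$. The first condition is
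$$e^{4\varepsilon}\lambda^\alpha<1.\tag{2.1}$$
Next we take a Euclidean norm on $E^c$ with $\|A^{\pm1}|_{E^c}\|<e^\varepsilon$, and declare $E^s,E^c,E^u$ orthogonal. When $d=2$ we use a fixed norm for which $A|_{E^c}$ is a rotation. Then we shrink the $\mathcal C^1$ neighborhood so that each $E^\sigma_f$ has slope at most $1/10$ over $E^\sigma$ and
$$\|Df|_{E^s_f}\|,\ \|Df^{-1}|_{E^u_f}\|<\lambda,\qquad \|Df|_{E^{cs}_f}\|,\ \|Df^{-1}|_{E^{cu}_f}\|<e^\varepsilon,\qquad \|M^{\pm1}\|<e^\varepsilon .$$
Here $M(x)\in GL(E^c)$ is $D_xf|_{E^c_f}$ read through the projection $E^c_f\to E^c$, so $M$ is $2\alpha$-Hölder. Since $\lambda e^{2\varepsilon}<1$, these inequalities make $f$ partially hyperbolic and center bunched in the sense of [BW].

Now fix a $\mathcal C^2$ diffeomorphism $f$ in this neighborhood. The letter $C$ denotes constants that may depend on all these choices, including $f$, but not on the scale $\delta$ introduced later, which tends to $0$.

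We lift everything to $\mathbb R^N$. The lift of $f$ is $F=A+\psi$ with $\psi$ periodic, hence bounded.

**Lemma 2.2.** *The following hold, and also hold with $s$ and $u$ exchanged.*

1. *Each leaf of $W^\sigma$ is the graph of a $\frac1{10}$-Lipschitz $\mathcal C^1$ map defined on all of $E^\sigma$.*
2. *$W^u(x)\cap W^{cs}(y)$ is a single point. If $y\in W^{cs}(x)$, so is $W^s(x)\cap W^c(y)$.*
3. *If $y\in W^{cs}(x)$, then $|(x-y)^u|\le C$.*

*Proof.* A leaf is complete, and its projection to $E^\sigma$ is a local diffeomorphism whose derivative has uniformly bounded inverse. The projection is therefore a covering, hence a diffeomorphism. This gives (1).

Two $\frac1{10}$-Lipschitz graphs over complementary subspaces meet exactly once, by the contraction principle. For (2) we apply this in $\mathbb R^N$ and in $W^{cs}(x)\cong E^{cs}$.

For (3), note that
$$A^{-k}(F^kx)^u-x^u=\sum_{j=0}^{k-1}A^{-j-1}\psi^u(F^jx)$$
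is uniformly bounded. Hence $|(x-y)^u|\le C+\lambda^k|F^kx-F^ky|\le C+2(\lambda e^\varepsilon)^k|x-y|$. Let $k\to\infty$. $\square$

We identify each center leaf with $E^c$ by $x\mapsto x^c$. This changes distances by a factor at most $2$. Maps between center leaves become maps of $E^c$, and integer translations become translations.

A *leg* is a pair $(x,y)$ with $y\in W^s(x)\cup W^u(x)$, and its *length* is $|x-y|$. Define $\pi:\mathbb R^N\to W^c(0)$ by
$$x'=W^u(x)\cap W^{cs}(0),\qquad \pi(x)=W^s(x')\cap W^c(0).$$
Let $\pi_t(x)$, $0\le t\le1$, be the path that goes from $x$ to $x'$ in $W^u(x)$ and then to $\pi(x)$ in $W^s(x')$, lying over straight segments of $E^u$ and $E^s$. It is continuous in $(t,x)$ because the foliations are continuous. By Lemma 2.2 we have $|x-x'|\le2|x|+C$ and $|x'-\pi(x)|\le 2|x'|+C$. Hence:

**(2.2)** *Any two points of the path $t\mapsto\pi_t(x)$ are joined by at most two legs of length at most $C(1+|x|)$.*

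## 3. Holonomies

The *holonomy* of a leg $(x,y)$ is the map $W^c(x)\to W^c(y)$ given by sliding along the stable or unstable leaves, according to the type of the leg. It sends $x$ to $y$.

Write $\|\cdot\|$ for the supremum norm and $[\,\cdot\,]_\eta$ for the $\eta$-Hölder constant. For $K\ge2$, we call a $\mathcal C^1$ diffeomorphism $g$ of $E^c$ *$K$-tame* if $\|Dg^{\pm1}\|\le K$ and $[Dg^{\pm1}]_\alpha\le K$. The chain rule gives
$$[D(g\circ h)]_\eta\le[Dg]_\eta\|Dh\|^{1+\eta}+\|Dg\|\,[Dh]_\eta .\tag{3.1}$$
So a composition of $j$ maps that are $K$-tame is $K^{3j}$-tame. Composing with translations does not affect tameness.

Put $\beta=4\varepsilon/|\log\lambda|$. We can make $\beta$ as small as we wish by the choice of $\varepsilon$.

**Proposition 3.1.** *Let $(x,y)$ be a leg of length at most $L$, where $L\ge1$. Then*

1. *$|(x-y)^c|\le CL^\beta$;*
2. *the holonomy of $(x,y)$ is $CL^\beta$-tame.*

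*Proof.* We treat a stable leg; for an unstable one use $F^{-1}$. Put $r_k=L\lambda^k$ and let $k_0\ge0$ be the first integer with $r_{k_0}\le1$. Then $e^{4\varepsilon k_0}\le CL^\beta$.

The numbers $a_k=|(F^kx-F^ky)^c|$ satisfy $a_k\le e^\varepsilon(a_{k+1}+C)$ because $\psi$ is bounded, and $a_{k_0}\le2$. Thus $a_0\le Ce^{\varepsilon k_0}$, which proves (1).

For a center leaf $W$ and $k\in\mathbb Z$, let $F^k_W$ be $F^k|_W$ regarded as a map of $E^c$. The derivative of $F_W=F^1_W$ is $M$, so (3.1) and induction give
$$\|DF^k_W\|\le e^{\varepsilon|k|},\qquad [DF^k_W]_{2\alpha}\le Ce^{2\varepsilon|k|}.\tag{3.2}$$
Let $H:W\to W'$ be the holonomy of $(x,y)$. By Lemma 2.2(3), every leg $(p,H(p))$ has length at most $CL$. Hence $F^k(p)$ and $F^k(H(p))$ are $Cr_k$-close in $\mathbb R^N$. It follows that the maps $H_k=(F^k_{W'})^{-1}\circ F^k_W$ satisfy
$$\|H_k-H\|\le Ce^{\varepsilon k}r_k\to0,\qquad \|DH_k\|+[DH_k]_{2\alpha}\le Ce^{4\varepsilon k}.$$

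To compare consecutive maps, write
$$H_{k+1}=(F^k_{W'})^{-1}\circ S_k\circ F^k_W,\qquad S_k=(F_{F^kW'})^{-1}\circ F_{F^kW}.$$
The points of the Lipschitz graphs $F^kW$ and $F^kW'$ over a given $z\in E^c$ are $Cr_k$-close, so $|S_k(z)-z|\le Cr_k$. Also $DS_k(z)=M(q')^{-1}M(q)$, where $q\in F^kW$ lies over $z$ and $q'\in F^kW'$ lies over $S_k(z)$. So $\|DS_k-\mathrm{Id}\|\le Cr_k^{2\alpha}$, and (3.2) yields
$$\|DH_{k+1}-DH_k\|\le Ce^{3\varepsilon k}r_k^{2\alpha}.$$
Every function $u$ satisfies $[u]_\alpha^2\le2\|u\|\,[u]_{2\alpha}$. Therefore, for $k\ge k_0$,
$$\|DH_{k+1}-DH_k\|+[DH_{k+1}-DH_k]_\alpha\le Ce^{4\varepsilon k}\lambda^{\alpha(k-k_0)}.$$
By (2.1) we can sum over $k\geq k_0$. We find that $H$ is $\mathcal C^1$, with $\|DH\|+[DH]_\alpha\le Ce^{4\varepsilon k_0}\le CL^\beta$. The same applies to $H^{-1}$, which is the holonomy of $(y,x)$. $\square$

**Corollary 3.2.** *A Borel set $Z\subset W^c(0)$ is null in $W^c(0)$ if and only if $\pi^{-1}(Z)$ is null in $\mathbb R^N$.*

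*Proof.* By Theorem 2.1(3) it is enough to show that $\pi:W^{cs}(0)\to W^c(0)$ is a $\mathcal C^1$ submersion. Consider on $W^{cs}(0)$ the $\mathcal C^1$ maps $p\mapsto(F^k_{W^c(0)})^{-1}((F^kp)^c)$. On each center leaf they are the maps $H_k$ above. So they converge to $\pi$, and their derivatives along $E^c_f$ converge to an invertible limit, both locally uniformly. Their derivatives along $E^s_f$ have norm at most $(e^\varepsilon\lambda)^k$, which tends to $0$. $\square$

## 4. A quantitative minimal property

Fix an exponent $b>0$. A *$\delta$-route* is a finite sequence of points of $\mathbb R^N$ in which each step is one of the following:

- a leg of length at most $\delta^{-b}$;
- a *jump* within a center leaf, which changes $x^c$ by at most $\delta$;
- a translation by an element of $\mathbb Z^N$.

Its *cost* is the number of legs and jumps. Routes can be reversed and concatenated.

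**Theorem 4.1.** *There are $b$ and $\ell$, depending only on $A$, such that the following holds if $\varepsilon$ is small enough. For all small $\delta$, any two points of $\mathbb R^N$ are joined by a $\delta$-route of cost at most $\ell$.*

We first record the form in which the theorem will be used.

**Corollary 4.2.** *Given $\theta\in(0,1)$, the following holds if $\varepsilon$ is small enough. Let $X\subset\mathbb R^N$ be $su$-saturated and $\mathbb Z^N$-invariant, and let $Y=X\cap W^c(0)$. For all small $\delta$ and all $x,y\in W^c(0)$ there is a $\delta^{-\theta}$-tame $g$ with $g(Y)=Y$ and $|g(x)-y|\le\delta$.*

*Proof.* Join $x$ to $y$ by a $\delta^2$-route of cost at most $\ell$. Compose the holonomies of its legs and its translations in order, omitting the jumps. The result is a map $g$ of $W^c(0)$ with $g(Y)=Y$. Each holonomy is $K$-tame with $K=C\delta^{-2b\beta}$. So $g$ is $K^{3\ell}$-tame, and the omitted jumps cause an error $|g(x)-y|\le\ell K^\ell\delta^2$. It suffices to have $6\ell b\beta<\theta$. $\square$

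In the rest of this section we prove Theorem 4.1 for $d=2$. Then $A|_{E^c}$ is a rotation by an angle $\omega$ which is not a rational multiple of a full turn. We need two lemmas.

**Lemma 4.3.** *There is $a>0$, depending only on $A$, such that for all small $\delta$ some $n\in\mathbb Z^N$ satisfies*
$$\delta^4\le|n^c|\le\delta^3,\qquad|n|\le\delta^{-a},\tag{4.1}$$
*and $An$ satisfies (4.1) as well.*

*Proof.* Choose $q\geq1$ such that $\rho=|e^{iq\omega}-1|$ lies in $(0,1)$. The integer matrix $B=A^q-\mathrm{Id}$ multiplies lengths in $E^c$ by $\rho$. Fix $n_0\in\mathbb Z^N$ with $n_0^c\ne0$, and take $n=B^kn_0$ for the first $k$ with $|n^c|\le\delta^3$. Then $|(An)^c|=|n^c|>\rho\delta^3$. Since $k\le3|\log\delta|/|\log\rho|+C$, both $|n|$ and $|An|$ are bounded by a fixed power of $1/\delta$. $\square$

Put $b=a+9$ and assume $b\beta<1/4$. By (2.2) and Proposition 3.1(1), for small $\delta$ we have:

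**(4.2)** *If $|p|\le C\delta^{-a-8}$, the legs in the path $\pi_t(p)$ have length at most $\delta^{-b}$, and $|(\pi_t(p)-p)^c|\le\delta^{-1/4}$.*

**Lemma 4.4.** *Let $x\in[0,1]^N$, let $n\in\mathbb Z^N$ satisfy (4.1), and put $v=n^c/|n^c|$. If $\delta$ is small, there is a path $\xi:[-1,1]\to W^c(0)\cong E^c$ such that*
$$|\delta\,\xi(s)-sv|\le C\delta^{3/4}$$
*and each $\xi(s)$ is joined to $x$ by a $\delta$-route of cost at most $7$.*

*Proof.* The points $x+kn$ with $0\le k\le\delta^{-3}$ have bounded center components. By (4.2), their images under $\pi$ lie in a disc of radius $C\delta^{-1/4}$. This disc is covered by $C\delta^{-5/2}$ squares of diameter $\delta$. So there are $k<k'$ such that $\pi(x+kn)$ and $\pi(x+k'n)$ lie in the same square.

Let $\gamma:[0,1]\to\mathbb R^N$ follow $\pi_t(x+kn)$, then the segment of $W^c(0)$ between these two points, and then $\pi_t(x+k'n)$ backwards. Its endpoints differ by $m=(k'-k)n$. Extend $\gamma$ to a continuous path on $\mathbb R$ by $\gamma(t+1)=\gamma(t)+m$. Translations cost nothing, so every $\gamma(t)$ is joined to $x$ by a $\delta$-route of cost at most $5$. Since $|m|\le\delta^{-a-3}$ and $|m^c|\le1$, we have
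$$|\gamma(t)|\le C(1+|t|)\,\delta^{-a-3},\qquad|\gamma(t)^c-tm^c|\le C\delta^{-1/4}.$$

Put $T=1/(\delta|m^c|)\le\delta^{-5}$ and $\xi(s)=\pi(\gamma(sT))$. For $|s|\le1$ we can apply (4.2) to $\gamma(sT)$. It shows that two more legs reach $\xi(s)$, and that $|\xi(s)-sv/\delta|\le C\delta^{-1/4}$. $\square$

*Proof of Theorem 4.1 for $d=2$.* We may suppose that the two points $x,y$ lie in $[0,1]^N$. Take $n$ from Lemma 4.3. Let $\xi_1$ and $\xi_2$ be the paths that Lemma 4.4 gives for $(x,n)$ and $(y,An)$. After scaling by $\delta$ they are uniformly close to the segments $[-v,v]$ and $[-Av,Av]$, which cross at a fixed angle. So the paths meet.

Indeed, the linear map $J(s,s')=sv-s'Av$ is invertible, and $\|J^{-1}\|$ depends only on $\omega$. The map
$$(s,s')\mapsto(s,s')-J^{-1}\big(\delta\xi_1(s)-\delta\xi_2(s')\big)$$
is bounded by $C\delta^{3/4}$, so it sends $[-1,1]^2$ into itself. By Brouwer's theorem it has a fixed point, and there $\xi_1(s)=\xi_2(s')$. Thus we can take $\ell=14$. $\square$

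## 5. Measure of the invariant sets

This section does not involve $f$. We identify $E^c$ isometrically with $\mathbb R^d$, with standard basis $e_1,\dots,e_d$.

**Theorem 5.1.** *There is $\theta=\theta(d,\alpha)\in(0,1)$ with the following property. Let $Y\subset\mathbb R^d$ be measurable. Suppose that for all small $\delta$ and all $x,y\in\mathbb R^d$ there is a $\delta^{-\theta}$-tame $g$ with $g(Y)=Y$ and $|g(x)-y|\le\delta$. Then $Y$ or its complement is null.*

Put $m=5d$ and define $\tau>0$ by $1-m^{-d}=m^{-\tau}$. Choose $\theta>0$ with
$$7d^2\theta<\tau/4,\qquad13\theta<\alpha/4,\tag{5.1}$$
and write $K=\delta^{-\theta}$. We first find $d$ maps that preserve $Y$ and look like independent translations near one point.

**Lemma 5.2.** *For all small $\delta$ there are $t\in[\delta^{1/2},\delta^{1/4}]$, a point $p$, a matrix $V$ with $\|V-t\,\mathrm{Id}\|\le t/2$, and $K^6$-tame maps $h_1,\dots,h_d$ such that*
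$$h_i(Y)=Y,\qquad h_i(p)=p+Ve_i,\qquad\|Dh_i(p)-\mathrm{Id}\|\le K^{-5}.$$

*Proof.* For each $y$ in the cube $[0,\delta^{1/4}]^d$ choose a $K$-tame $g_y$ with $g_y(Y)=Y$ and $|g_y(0)-y|\le\delta$. Divide the matrices of norm at most $K$ into at most $CK^{7d^2}$ classes of diameter at most $K^{-6}$. Color $y$ by the class of $Dg_y(0)$.

Divide the cube into $m^d$ equal children, divide these in the same way, and so on. Let $k$ be the first integer with $m^{-k}\le\delta^{1/4}$. We claim that for some cube of generation less than $k$, one color occurs in all its children. Otherwise each color occurs in at most $(m^d-1)^k$ of the $m^{dk}$ cubes of generation $k$. Then
$$1\le CK^{7d^2}m^{-\tau k}\le CK^{7d^2}\delta^{\tau/4},$$
which is false for small $\delta$ by (5.1).

Write the cube found as $o+[0,t]^d$, and note that $\delta^{1/2}\le t\le\delta^{1/4}$. Choose points $y_0,y_1,\dots,y_d$ of the common color in the children containing the corners $o,\,o+te_1,\dots,o+te_d$. Put
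$$p=g_{y_0}(0),\qquad Ve_i=g_{y_i}(0)-p,\qquad h_i=g_{y_i}\circ g_{y_0}^{-1}.$$
Then $\|V-t\,\mathrm{Id}\|\le\sqrt d\,(2\sqrt d\,t/m+2\delta)\le t/2$. Finally,
$$Dh_i(p)-\mathrm{Id}=\big(Dg_{y_i}(0)-Dg_{y_0}(0)\big)Dg_{y_0}(0)^{-1}$$
has norm at most $K^{-5}$. $\square$

Tile $\mathbb R^d$ by the parallelepipeds $\Delta_\nu=p+V(\nu+[0,1)^d)$, $\nu\in\mathbb Z^d$. They have diameter less than $2\sqrt d\,t$ and volume at least $(t/2)^d$. Put
$$\mu(\nu)=\frac{\operatorname{vol}(Y\cap\Delta_\nu)}{\operatorname{vol}(\Delta_\nu)},\qquad R=10\sqrt d\,K^2 .$$

**Lemma 5.3.** *If $|\nu|\le R$, then $|\mu(\nu)-\mu(0)|\le C/K$.*

*Proof.* These tiles lie in a ball of radius $CK^2t$ about $p$. By (5.1) we have $K^{13}t^\alpha\le1$. So on that ball
$$\|Dh_i-\mathrm{Id}\|\le K^{-5}+K^6(CK^2t)^\alpha\le CK^{-5},\qquad|h_i(z)-z-Ve_i|\le CK^{-3}t.$$
Thus $h_i$ sends $Y\cap\Delta_\nu$ into the part of $Y$ within $CK^{-3}t$ of $\Delta_{\nu+e_i}$, with Jacobian at least $1-CK^{-5}$. This gives $\mu(\nu)\le\mu(\nu+e_i)+CK^{-3}$. The same argument for the complement of $Y$ gives $\mu(\nu)\ge\mu(\nu+e_i)-CK^{-3}$. Now join $0$ to $\nu$ by at most $CK^2$ unit steps inside the ball of radius $R$. $\square$

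*Proof of Theorem 5.1.* We show that if $Y$ has positive measure, then $\mu(0)\to1$ as $\delta\to0$. By symmetry, $\mu(0)\to0$ if the complement has positive measure, so the two cannot both happen.

Let $x$ be a density point of $Y$. Take a $K$-tame $g$ with $g(Y)=Y$ and $|g(x)-p|\le\delta$. Put $r=2\sqrt d\,Kt$, which tends to $0$ with $\delta$. Let $U$ be the union of the tiles that meet $g(B(x,r))$. Since $g$ and $g^{-1}$ are $K$-Lipschitz,
$$g(B(x,r))\subset U\subset g(B(x,2r))\subset B(p,5\sqrt d\,K^2t).$$
In particular every tile $\Delta_\nu$ in $U$ has $|\nu|\le R$.

For $z\in B(x,2r)$ we have $\|Dg(x)^{-1}Dg(z)-\mathrm{Id}\|\le K^2(2r)^\alpha$, which tends to $0$ by (5.1). So for small $\delta$ the Jacobian of $g$ varies by a factor at most $2$ on this ball. Hence
$$\frac{\operatorname{vol}(U\setminus Y)}{\operatorname{vol}(U)}\le2\,\frac{\operatorname{vol}(B(x,2r)\setminus Y)}{\operatorname{vol}(B(x,r))}\longrightarrow0 .$$
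By Lemma 5.3 the left side differs from $1-\mu(0)$ by at most $C/K$. Thus $\mu(0)\to1$. $\square$

## 6. End of the proof

*Proof of Theorem 1.1.* Take $\theta$ from Theorem 5.1, and then $\varepsilon$ small enough for Corollary 4.2. Both depend only on $A$. Let $f$ be a volume preserving $\mathcal C^2$ diffeomorphism in the corresponding $\mathcal C^1$ neighborhood. Let $X\subset\mathbb R^N$ be the lift of a measurable $su$-saturated set, and put $Y=X\cap W^c(0)$. Then $X=\pi^{-1}(Y)$.

We check that $Y$ is measurable. Take $\sigma$-compact sets $X_1\subset X$ and $X_2\subset\mathbb R^N\setminus X$ whose union has full measure. Their images under $\pi$ are $\sigma$-compact subsets of $Y$ and of its complement. By Corollary 3.2 these images cover almost all of $W^c(0)$.

By Corollary 4.2 and Theorem 5.1, $Y$ or its complement is null. By Corollary 3.2 the same holds for $X$. So $f$ is essentially accessible, and it is ergodic by Theorem A. $\square$

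## Appendix A. Centers of any dimension

The hypothesis $d=2$ was used only to prove Theorem 4.1. Here we prove that theorem for every $d$, and Theorem 1.3 then follows as in Section 6. The argument is a quantitative version of the principle that a contractible periodic open set is all of $\mathbb R^N$ [RH, Proposition 4.2]. Its algebraic part is the usual construction of chain maps and chain homotopies on a Koszul complex.

**Lemma A.1.** *There is $a>0$, depending only on $A$, such that for all small $\delta$ there are linearly independent $n_1,\dots,n_N\in\mathbb Z^N$ with $|n_i^c|\le\delta^{d+1}$ and $|n_i|\le\delta^{-a}$.*

*Proof.* Choose $q\geq1$ such that $|\zeta^q-1|<1/2$ for every eigenvalue $\zeta$ of modulus one. The integer matrix $B=A^q-\mathrm{Id}$ is nonsingular because $A$ is ergodic. We have $\|B^k|_{E^c}\|\le C2^{-k}$ and $\|B^k\|\le C\rho^k$, where $\rho$ is one plus the spectral radius of $B$. Take the columns of $B^k$ for $k=\lceil(d+2)\log_2(1/\delta)\rceil$. $\square$

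Put $b=a+d+2$ and assume $b\beta<1/(2d)$. Let $U_j$ be the set of points joined to $0$ by a $\delta$-route of cost at most $j$. It is $\mathbb Z^N$-invariant. We shall prove that $U_{3N}=\mathbb R^N$, so that $\ell=6N$ works.

We use cubical singular chains with coefficients in $\mathbb F_2$. They form a module over $\Lambda=\mathbb F_2[t_1^{\pm1},\dots,t_N^{\pm1}]$, where $t_i$ is the translation by $n_i$. Call a chain *confined* if it lies in
$$\{x:\ |x|\le C\delta^{-a-d-1},\ |x^c|\le C\delta^{-1/(2d)}\}.$$
Call a polynomial in one variable $t_i$ *admissible* if it is nonzero and has degree at most $C\delta^{-d-1}$.

Multiplication by an admissible polynomial keeps a chain confined, with a larger $C$. By (2.2) and Proposition 3.1(1), so does the homotopy $\pi_t$, and the legs it uses have length at most $\delta^{-b}$. We enlarge $C$ a number of times that depends only on $N$.

**Lemma A.2.** *Let $z$ be a confined cycle in $U_j$ and let $1\le i\le N$. There is an admissible $Q\in\mathbb F_2[t_i]$ such that $Qz$ bounds a confined chain in $U_{j+3}$.*

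*Proof.* For $0\le k\le\delta^{-d-1}$, the homotopy $\pi_t$ gives a confined chain in $U_{j+2}$ with boundary $t_i^kz+\pi_*(t_i^kz)$. Tile $W^c(0)\cong E^c$ by a grid of closed cubes of diameter $\delta$. Let $Z$ be the union of those that meet the support of some $\pi_*(t_i^kz)$. Then $Z\subset U_{j+3}$, the chains in $Z$ are confined, and $Z$ is a complex with at most $C\delta^{-d-1/2}$ cells. Its homology therefore has dimension less than $\delta^{-d-1}$. So the classes of the cycles $\pi_*(t_i^kz)$ in $Z$ satisfy a nontrivial linear relation, whose coefficients define $Q$. $\square$

Below, $I$ and $J$ are subsets of $S=\{1,\dots,N\}$.

**Lemma A.3.** *There are admissible $Q_i\in\mathbb F_2[t_i]$ and $|I|$-chains $z_I$ in $U_{3N}$ such that $z_\emptyset$ is the point $0$ and, with $P_i=(1+t_i)Q_i$,*
$$\partial z_I=\sum_{i\in I}P_i\,z_{I\setminus i}.\tag{A.1}$$

*Proof.* Start with $Q_i=1$ and $z_\emptyset$. Suppose we have admissible $Q_i$ and, for $|I|\le j$, confined chains $z_I$ in $U_{3j}$ satisfying (A.1). For $|J|=j+1$ the chain $c_J=\sum_{i\in J}P_iz_{J\setminus i}$ is a confined cycle, since each term of its boundary occurs twice.

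Apply Lemma A.2 to each $c_J$ and multiply the resulting polynomials. We get admissible $R_i\in\mathbb F_2[t_i]$ such that every $R_ic_J$ bounds a confined chain in $U_{3j+3}$. Replace $Q_i$ by $R_iQ_i$ and $z_I$ by $(\prod_{i\in I}R_i)z_I$. This preserves (A.1) and turns $c_J$ into $(\prod_{i\in J}R_i)c_J$. The latter bounds a confined chain in $U_{3j+3}$, which we call $z_J$. After $N$ steps the lemma is proved. $\square$

*Proof of Theorem 4.1.* Suppose that $y\notin U_{3N}$. Let $\Omega$ be the complement of $y+\sum_i\mathbb Zn_i$, so that $U_{3N}\subset\Omega$. Let $\kappa_I$ be the cube based at $y-\frac12\sum_{i\in S} n_i$ and spanned by the $n_i$ with $i\in I$. Then $\partial\kappa_I=\sum_{i\in I}(1+t_i)\kappa_{I\setminus i}$, and $\kappa_I$ lies in $\Omega$ for $I\ne S$. The reduced homology of $\Omega$ vanishes below degree $N-1$, and $H_{N-1}(\Omega)$ is the free $\Lambda$-module generated by $[\partial\kappa_S]$.

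The chains $u_I=z_I+(\prod_{i\in I}Q_i)\kappa_I$ also satisfy (A.1). For $|I|\le N-1$ we define inductively chains in $\Omega$ by
$$v_I=u_I+\sum_{i\in I}P_i\,w_{I\setminus i},\qquad\partial w_I=v_I\quad\text{if }|I|\le N-2.$$
To see that this is possible, note that $v_\emptyset$ is a sum of two points, hence a reduced cycle. For nonempty $I\subset S$, once the $v_{I\setminus i}$ are defined, the terms containing $w$ cancel in pairs and give
$$\sum_{i\in I}P_i\,v_{I\setminus i}=\sum_{i\in I}P_i\,u_{I\setminus i}=\partial u_I.\tag{A.2}$$
So each $v_I$ is a cycle, and it bounds in $\Omega$ when $|I|\le N-2$.

Now take $I=S$ in (A.2) and pass to $H_{N-1}(\Omega)\cong\Lambda$. Since $z_S$ lies in $\Omega$, the class of $\partial u_S$ is $Q_1\cdots Q_N$. So this product belongs to the ideal $(P_1,\dots,P_N)$. On the other hand,
$$\Lambda/(P_1,\dots,P_N)=\bigotimes_{i=1}^N\mathbb F_2[t_i^{\pm1}]/(P_i),$$
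and $Q_i$ is nonzero in the $i$-th factor because $1+t_i$ is not a unit. A tensor product of nonzero vectors is nonzero. This contradiction shows that $U_{3N}=\mathbb R^N$. $\square$
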